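# The exact range of exponents in nonuniformly elliptic Schauder theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study local minimizers of convex integrals $\int F(x,Du)\,dx$ with $(p,q)$-growth and $\alpha$-Hölder dependence on $x$. We prove that bounded scalar minimizers are locally Lipschitz if
$$q<p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}.$$
We assume neither an upper bound on $\partial_{zz}F$ nor the absence of a Lavrentiev gap. The threshold is optimal for every $n\ge2$, $p>1$ and $\alpha\in(0,1]$. For $1\le p\le n$ we also reach the endpoint $q=p+\alpha$, under a mild extra condition when $\alpha=1$. For bounded vector-valued minimizers we prove $W^{1,q}$-regularity when $q<p+\alpha$, and we show that this can fail at the endpoint.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$. Let $F:\Omega\times\mathbb R^{N\times n}\to[0,\infty)$ be measurable in $x$ and $C^1$ in $z$. Write $A=\partial_zF$ and $\langle z\rangle=1+|z|$. Fix
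$$p>0,\quad \bar p=\max\{p,1\}\le q,\quad \alpha\in(0,1],\quad \nu,L>0,\quad\lambda\ge0 .$$
Our hypotheses, together called (H), are
$$\nu|z|^{\bar p}-L\le F(x,z)\le L\langle z\rangle^q,\tag{H1}$$
$$(A(x,z)-A(x,z'))\cdot(z-z')\ge\nu(\lambda^2+|z|^2+|z'|^2)^{\frac{p-2}2}|z-z'|^2,\tag{H2}$$
$$|A(x,z)-A(y,z)|\le L|x-y|^\alpha\langle z\rangle^{q-1}.\tag{H3}$$
The range $p\le1$ covers $\mu$-elliptic integrands, with $\mu=2-p$. In one borderline case we also use
$$|A(x,z)-A(x,z')|\le L\langle z\rangle^{q-2}\quad\text{for }|z-z'|\le1.\tag{H4}$$

A map $u\in W^{1,1}_{\rm loc}(\Omega,\mathbb R^N)$ is a *local minimizer* if $F(\cdot,Du)\in L^1_{\rm loc}$ and no compactly supported $W^{1,1}$ perturbation lowers its energy.

Schauder theory is usually developed under the following stronger conditions, where $p>1$, $\lambda\le 1$, $H=\lambda^2+|z|^2$, and $F(x,\cdot)$ is $C^2$ away from $0$:
$$\begin{gathered}H^{p/2}\le F\le L(H^{q/2}+H^{p/2}),\qquad H^{\frac{p-2}2}I\le\partial_{zz}F\le L(H^{\frac{q-2}2}+H^{\frac{p-2}2})I,\\ |A(x,z)-A(y,z)|\le L|x-y|^\alpha(H^{\frac{q-1}2}+H^{\frac{p-1}2}).\end{gathered}\tag{S}$$
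Conditions (S) imply (H1)–(H4).

### Previous results

De Filippis and Mingione [10] proved two general theorems, both assuming that a Lavrentiev gap vanishes.

* Under (H) with $p>1$, bounded vector-valued minimizers belong to $W^{1,q}_{\rm loc}$ if $q<p+\alpha\min\{1,p/2\}$ [10, Theorem 3].
* Scalar minimizers of $\mu$-elliptic integrals with $W^{1,r}$ coefficients, $r>n$, and an upper bound on $\partial_{zz}F$ are locally Lipschitz if $q/p<1+\alpha/n$ [10, Theorem 4]. Here $p=2-\mu$ and $\alpha=1-n/r$. These integrands satisfy (H) locally, by Morrey's embedding.

To my knowledge, the best results for general scalar integrands with Hölder coefficients are in their later paper [11]. Assume (S) and that the Lavrentiev gap vanishes. Then $Du$ is locally Hölder continuous if
$$q/p<1+\alpha/n.\tag{1.1}$$
If $u$ is bounded, $p\le n$ and $q<p+\alpha\min\{1,p/2\}$, they obtain $Du\in L^s_{\rm loc}$ for all finite $s$. Condition (1.1) is sharp in the sense that counterexamples exist when $p<n<n+\alpha<q$ [15].

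More is known under additional structure. Bounded minimizers of double phase and other pointwise uniformly elliptic integrals are regular for $q\le p+\alpha$ [2, 6, 16]. Bounded minimizers of double phase integrals at nearly linear growth are regular for $q<1+\alpha$ [9]; see also [8]. For Sobolev coefficients, see [13, 14].

Two exponents will matter:
$$q_b=p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\},\qquad q_s=\begin{cases}\dfrac{(n-1)\bar p}{n-1-\bar p}&\text{if }\bar p<n-1,\\ \infty&\text{otherwise.}\end{cases}$$
The exponent $q_s$ is the threshold for local boundedness [18, 20]. The exponent $q_b$ is the threshold for density of smooth functions in double phase spaces. Counterexamples for $q>q_b$ are due to Balci, Diening and Surnachev [1]. Positive results are due to Bulíček, Gwiazda and Skrzeczkowski [5] and, in the remaining range with $p>n$, to Hästö and Ok [17].

### New results

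We show that these two exponents govern Lipschitz regularity in the whole class (H).

**Theorem 1.** *Let $N=1$ and assume (H). Suppose that either*

1. *$q<q_b$; or*
2. *$1\le p\le n$ and $q=q_b=p+\alpha$, with (H4) assumed in addition if $\alpha=1$.*

*Then every locally bounded local minimizer is locally Lipschitz. If also $q\le q_s$, then every local minimizer is locally Lipschitz. If (S) holds, these minimizers have locally Hölder continuous gradient.*

**Theorem 2.** *Let $N\ge1$ and assume (H) with $q<P:=p+\alpha\max\{1,p/n\}$. Then every locally bounded local minimizer belongs to $W^{1,s}_{\rm loc}$ for all $1\le s<P$.*

**Theorem 3.** *Let $n\ge2$, $p>1$ and $\alpha\in(0,1]$. In each of the following cases there is an integrand satisfying (H) with a local minimizer $u$ as described.*

* (a) *$N=1$ and $q>q_b$: $u$ is bounded but not locally Lipschitz.*
* (b) *$N=1$ and $q>q_s$: $u$ is not locally bounded.*
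* (c) *$N=n$, and either $n-\alpha\le p<n$ and $q\ge P$, or $p\ge n$ and $q>P$: $u$ is bounded but $Du\notin L^q_{\rm loc}$.*

*In (a) and (c) the integrand satisfies (S), and even $F\approx|z|^p$ and $\partial_{zz}F\approx|z|^{p-2}I$.*

Part (b) is a variant of Marcellini's example [20], included for completeness. The results improve on [10, 11] as follows.

* For every $p\neq n$ we have $p(1+\alpha/n)<\min\{q_b,q_s\}$, so the range (1.1) is strictly enlarged, even without assuming boundedness. For $p=n$ we add the endpoint. For example, when $n=3$ and $p=2$, the range under (S) grows from $q<2+2\alpha/3$ to $q\le2+\alpha$.
* For $1<p\le n$, all bounded scalar minimizers in the class (S) have locally Hölder continuous gradient **if and only if** $q\le p+\alpha$.
* The Lavrentiev hypothesis is removed throughout. For Lipschitz regularity, so is the upper bound on $\partial_{zz}F$, except for (H4) in the case noted.
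* In the vectorial case, the factor $\min\{1,p/2\}$ in [10, Theorem 3] is removed.

Theorem 1 also applies, with $p=1$, to the model of [10, Theorem 1],
$$|z|\log(1+|z|)+a(x)(1+|z|^2)^{q/2},\qquad 0\le a\in C^{0,\alpha}.$$
Its bounded minimizers are locally Lipschitz for $1<q\le1+\alpha$.

The endpoint $q=q_b$ is not settled here when $p>n$, when $p<1$, or when $\alpha=1$ and (H4) fails.

**Sources of ideas.** Convex comparison in place of a doubling condition appears in [7]. The radial cut-off in Lemma 3.1 comes from [3, 18]. Testing with powers of finite differences is used in [4, 11]. Section 6 is inspired by the Ishii–Lions method [19], with exponential averages in place of maxima. The examples for (a) and (c) are modelled on those of Meyers [21] and De Giorgi [12].

## 2. Preliminaries

Assume (H) throughout. If $q=\bar p$ in Theorem 1 or 2, we may increase $q$ slightly, so we assume $q>\bar p$. Put $m=\max\{2,p\}$, and interpret $C^{0,0}$ as $L^\infty$.

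By (H2), $F(x,\cdot)$ is convex. With (H1) this gives $|A(x,z)|\le C\langle z\rangle^{q-1}$. Also, (H2) implies
$$(A(x,z)-A(x,z'))\cdot(z-z')\ge c\Lambda^{p-m}|z-z'|^m\quad\text{if }\Lambda\ge\max\{1,|z|,|z'|\}.\tag{2.1}$$
Define
$$\mathcal B(x;z,\zeta)=F(x,z)-F(x,\zeta)-A(x,\zeta)\cdot(z-\zeta)\ge0.$$

**Lemma 2.1.** *Let $\Lambda\ge1$, $|\zeta|\le2\Lambda$ and $t=|z-\zeta|/\Lambda$. Then*
$$\mathcal B(x;z,\zeta)\ge c\Lambda^p\min\{t^m,t\}.$$
*If $p\ge1$, then also $t\log(1+t)\le C(1+\Lambda^{-p}\mathcal B(x;z,\zeta))$.*

*Proof.* Let $e=(z-\zeta)/|z-\zeta|$ and $j(\tau)=(A(x,\zeta+\tau\Lambda e)-A(x,\zeta))\cdot e$. Then $j$ is nondecreasing and $\mathcal B=\Lambda\int_0^tj$. By (2.1), $j(\tau)\ge c\Lambda^{p-1}\tau^{m-1}$ for $\tau\le1$, which proves the first claim.

For $\tau\ge1$, (2.1) gives $j(2\tau)-j(\tau)\ge c(\tau\Lambda)^{p-1}$. If $p\ge1$, it follows that $j(\tau)\ge c\Lambda^{p-1}\log(1+\tau)$ for $\tau\ge1$. This proves the second claim. ∎

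**Lemma 2.2.** *Let $u$ be a local minimizer. Suppose $\varphi\in W^{1,1}$ has compact support and $D\varphi=\theta(\xi-Du)$, where $\theta\ge0$ is bounded with compact support. Then*
$$\int\theta F(x,Du)\le\int\theta F(x,\xi).$$

*Proof.* Dividing $\varphi$ and $\theta$ by a constant, assume $\theta\le1$. By convexity,
$$F(x,Du+D\varphi)\le(1-\theta)F(x,Du)+\theta F(x,\xi).$$
Integrate and use minimality. ∎

## 3. Boundedness and Hölder continuity

In this section $N=1$, $u$ is a local minimizer, and only convexity and (H1) are used. The first lemma is essentially the theorem of [18].

**Lemma 3.1.** *If $q\le q_s$, then $u\in L^\infty_{\rm loc}$.*

*Proof.* Fix $B_R\Subset\Omega$ with $R\le1$, and let $R/2\le\rho<\sigma\le R$. Put $v=(u-k)_+$ and $J(k,\sigma)=\int_{B_\sigma}(v^{\bar p}+|Dv|^{\bar p})$.

Let $S$ be the set of $t\in(\rho,\sigma)$ with
$$\int_{\partial B_t}(v^{\bar p}+|Dv|^{\bar p})\le \frac{2J(k,\sigma)}{\sigma-\rho}.$$
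Then $|S|\ge(\sigma-\rho)/2$. Set $\chi(x)=|S\cap(|x|,\infty)|/|S|$. Apply Lemma 2.2 with $\varphi=-\chi^qv$, $\theta=\chi^q1_{\{u>k\}}$ and $\xi=-qvD\chi/\chi$. By (H1),
$$\int_{B_\rho}|Dv|^{\bar p}\le C\int v^q|D\chi|^q+C|B_\sigma\cap\{u>k\}|.$$
Since $q\le q_s$, the Sobolev inequality on the spheres $\partial B_t$, $t\in S$, bounds the first term by $C(\sigma-\rho)^{-2q}J(k,\sigma)^{q/\bar p}$.

Let $p_1=\bar pn/(n-1)$ and $0<k-l\le1$. Both $|B_\sigma\cap\{u>k\}|$ and $\int_{B_\sigma}v^{\bar p}$ are at most $(k-l)^{-p_1}\int_{B_\sigma}(u-l)_+^{p_1}$. The Sobolev inequality on $B_\sigma$ now yields
$$J(k,\rho)\le C(\sigma-\rho)^{-2q}J(l,\sigma)^{q/\bar p}+C(k-l)^{-p_1}J(l,\sigma)^{n/(n-1)}.$$

Put $J_j=J(k_0+1-2^{-j},(1+2^{-j})R/2)$. This sequence is nonincreasing, and $J_0\to0$ as $k_0\to\infty$. Once $J_0\le1$, we have $J_{j+1}\le C^{j+1}J_j^{1+\epsilon}$, with $C,\epsilon>0$ independent of $k_0$. So $J_j\to0$ for large $k_0$, and $u\le k_0+1$ on $B_{R/2}$. The same argument applies to $-u$ and $F(x,-z)$. ∎

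The next lemma improves Morrey's exponent $1-n/p$, whatever the value of $q$.

**Lemma 3.2.** *If $p>n$, then $u\in C^{0,\gamma}_{\rm loc}$ with $\gamma=\frac{p-n}{p-1}$.*

*Proof.* By Morrey's theorem $u$ is continuous. Fix a ball $B_{3R}\Subset\Omega$ with $R\le1$, and normalize so that its centre is $0$ and $u(0)=0$. Constants may depend on $R$ and $\sup_{B_{3R}}|u|$. For $0<r<R$, put $\omega=r+\sup_{B_r}|u|$.

The sets $E_t=\{x\in B_{2R}:|u(x)-t|x||<\omega\}$ satisfy
$$\int_0^1|E_t|\,dt\le\int_{B_{2R}}\frac{2\omega}{|x|}\,dx\le C\omega.$$
Choose $t\in[0,1]$ with $|E_t|\le C\omega$, and note that $B_r\subset E_t$. Let $w$ be the truncation of $u-t|x|$ at the levels $\pm\omega$.

Take cut-offs $\chi_1\in C_c^\infty(B_{2R})$ and $\chi_2\in C_c^\infty(B_{3R})$, equal to $1$ on $B_R$ and $B_{2R}$ respectively. Set
$$\varphi=-\chi_1w-\omega\chi_2^qu,\qquad\theta=\chi_11_{E_t}+\omega\chi_2^q.$$
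Then $D\varphi=\theta(\xi-Du)$ with $\theta|\xi|\le\theta+C\omega\chi_2^{q-1}$. Since $\theta\ge\omega\chi_2^q$,
$$\theta\langle\xi\rangle^q\le C\theta+C\theta^{1-q}\omega^q\chi_2^{q(q-1)}\le C(\theta+\omega).$$
Lemma 2.2 and (H1) give $\int_{B_r}|Du|^p\le C(|E_t|+\omega)\le C\omega$. By Morrey's inequality,
$$\omega^p\le Cr^p+Cr^{p-n}\int_{B_r}|Du|^p\le Cr^{p-n}\omega.$$
Thus $\omega\le Cr^\gamma$, locally uniformly in the centre. ∎

## 4. Higher integrability

**Proposition 4.1.** *Let $N\ge1$ and $0\le\gamma<1$. Let $u\in C^{0,\gamma}_{\rm loc}$ be a local minimizer, and assume*
$$q<P_\gamma:=p+\frac{\alpha}{1-\gamma}.$$
*Then $Du\in L^s_{\rm loc}$ for all $1\le s<P_\gamma$.*

*Proof.* Suppose $Du\in L^s_{\rm loc}$ for some $s\in[1,q]$. We show that $Du\in L^t_{\rm loc}$ for every $1\le t<s+P_\gamma-q$. Starting from $s=1$, finitely many applications reach $s=q$, and one more proves the proposition.

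Fix a ball $B$ with $3B\Subset\Omega$ and a cut-off $\chi\in C_c^\infty(2B)$ equal to $1$ on $B$. Put $\eta=\chi^q$. For small $r$, let $\rho_r$ be a standard even mollifier supported in $B_r(0)$, and put $v=u*\rho_r$. For $|h|\le r$, write $v^h=v(\cdot-h)$. On a fixed neighbourhood of $\overline{2B}$,
$$\langle Dv\rangle\le\Lambda:=C_0r^{\gamma-1},\quad\|Dv\|_{L^s}\le C,\quad\|u-v^h\|_{L^s}\le Cr,\quad|u-v^h|\le C.$$
In particular, $\langle Dv\rangle^{q-1}\le\Lambda^{q-s}\langle Dv\rangle^{s-1}$.

Apply Lemma 2.2 with $\varphi=\eta(v^h-u)$, $\theta=\eta$ and $\xi=Dv^h+q(v^h-u)\otimes D\chi/\chi$. The growth of $A$ and Hölder's inequality give
$$\int\eta\,[F(x,Du)-F(x,Dv^h)]\le C\int_{2B}\big(\langle Dv^h\rangle^{q-1}|u-v^h|+|u-v^h|^q\big)\le Cr\Lambda^{q-s}.$$
The left side equals $\int\eta\,\mathcal B(x;Du,Dv^h)+T(h)$, where, after the substitution $x=y+h$,
$$T(h)=\int\eta(y+h)A(y+h,Dv(y))\cdot(Du(y+h)-Dv(y))\,dy.$$

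We now average in $h$. Since $\int\rho_r(h)(Du(y+h)-Dv(y))\,dh=0$, we may subtract $\eta(y)A(y,Dv(y))$ from the first factor. By (H3),
$$\Big|\int\rho_rT\,dh\Big|\le Cr^\alpha\iint\rho_r(h)\langle Dv(y)\rangle^{q-1}\big(|Du(y+h)|+|Dv(y)|\big)\,dy\,dh\le Cr^\alpha\Lambda^{q-s},$$
where $y$ ranges over the neighbourhood above.

By Lemma 2.1, $\mathcal B(x;Du,Dv^h)\ge c\Lambda^p$ wherever $|Du|\ge2\Lambda$. Hence
$$|B\cap\{|Du|\ge2\Lambda\}|\le Cr^\alpha\Lambda^{q-s-p}\le C\Lambda^{-(s+P_\gamma-q)}$$
for all large $\Lambda$. This proves the claim. ∎

**Proof of Theorem 2.** Take $\gamma=0$ if $p\le n$, and $\gamma=1-n/p$ if $p>n$. ∎

## 5. Lipschitz regularity below the threshold

**Proposition 5.1.** *In Proposition 4.1, if $N=1$, then $u$ is locally Lipschitz.*

*Proof.* We know that $u\in W^{1,q}_{\rm loc}$. Hence $\int A(x,Du)\cdot D\varphi=0$ for all compactly supported $\varphi\in W^{1,q}$.

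Fix a ball $B\Subset\Omega$, a cut-off $\eta\in C_c^\infty(B)$ with $0\le\eta\le1$, and a unit vector $e$. For $0<h\le h_0$, with $h_0$ small, put
$$u_h=u(\cdot+he),\qquad f_h=\frac{(\eta u)(\cdot+he)-\eta u}{h}.$$
Then $f_h$ has compact support in $B$ and $|f_h|\le Ch^{\gamma-1}$. On $B$ define
$$\Gamma=1+|Du|+|Du_h|+\frac{|u_h-u|}h+|f_h|,\qquad \mathcal E=\Gamma^{p-m}|hDf_h|^m.$$
If $Du\in L^s_{\rm loc}$, then $\|\Gamma\|_{L^s(B)}$ is bounded uniformly in $h$.

**Step 1: two inequalities.** The product rule gives
$$|hDf_h-\eta(Du_h-Du)|\le Ch\Gamma.\tag{5.1}$$
In particular, $|hDf_h|\le C\Gamma$.

Let $\psi\ge0$ be piecewise continuous and locally bounded. Test the equations for $u_h$ and $u$ with $h\int_0^{f_h}\psi$, and subtract. By (H3) and (5.1),
$$\int_B\psi(f_h)\,\eta\,(A(x,Du_h)-A(x,Du))\cdot(Du_h-Du)\le Ch^\alpha\int_B\psi(f_h)\Gamma^q.$$
Using (2.1), (5.1) and $\eta^m\le\eta$, we obtain
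$$\int_B\psi(f_h)\,\mathcal E\le Ch^\alpha\int_B\psi(f_h)\Gamma^q,\tag{5.2}$$
with $C$ independent of $\psi$ and $h$.

Next, let $\Psi$ be nondecreasing, locally Lipschitz and zero on $(-\infty,0]$. Since $f_{2h}(x)=\frac12(f_h(x)+f_h(x+he))$,
$$\Psi(f_h(x))\le\Psi(f_{2h}(x))+|\Psi(f_h(x+he))-\Psi(f_h(x))|.$$
Integrating over $\mathbb R^n$ gives
$$\int\Psi(f_h)\le\int\Psi(f_{2h})+\int\Psi'(f_h)|hDf_h|.\tag{5.3}$$

**Step 2: all finite exponents.** Suppose $Du\in L^s_{\rm loc}$ with $s\ge q$. Put
$$\tau=\alpha-(1-\gamma)(q-p)>0,\qquad\delta=h^{\tau/(m+1)},\qquad f=(f_h)_+.$$
At a point where $f>0$, one of three cases occurs.

* If $f\le\delta\Gamma$, then $f^{s-1}|hDf_h|\le C\delta^{q-1}\Gamma^s$.
* If $|hDf_h|\le\delta\Gamma$, then $f^{s-1}|hDf_h|\le\delta\Gamma^s$.
* Otherwise $f\le\Gamma\le f/\delta$ and $|hDf_h|\le\delta^{1-m}\Gamma^{1-p}\mathcal E\le\delta^{-m}f^{1-p}\mathcal E$.

By (5.2) and $f^{q-p}\le Ch^{-(1-\gamma)(q-p)}$, we have $\int f^{s-p}\mathcal E\le Ch^\tau\int_B\Gamma^s$. Combining the three cases,
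$$\int f^{s-1}|hDf_h|\le C(\delta^{q-1}+\delta+\delta^{-m}h^\tau)\le Ch^{2\epsilon},\qquad \epsilon:=\frac{\tau\min\{q-1,1\}}{2(m+1)}.$$
Take $\Psi(t)=t_+^{s+\epsilon}$ in (5.3) and use $f\le C/h$:
$$\int(f_h)_+^{s+\epsilon}\le\int(f_{2h})_+^{s+\epsilon}+Ch^\epsilon.$$
Sum over $h=2^{-j}h_0$. Since $f_h\to\partial_e(\eta u)$ in $L^1$, Fatou's lemma gives $(\partial_e(\eta u))_+\in L^{s+\epsilon}$. As $e$ and $\eta$ are arbitrary, $Du\in L^{s+\epsilon}_{\rm loc}$. The gain $\epsilon$ does not depend on $s$, so $Du\in L^s_{\rm loc}$ for all finite $s$.

**Step 3: the uniform bound.** Put $\beta=\alpha/(2m)$ and $\theta=\beta/(2n)$. For $k\ge0$ define
$$E_k=\{f_h>k\},\qquad I(k)=\int(f_h-k)_+,\qquad M_h=\operatorname{ess\,sup}f_h\in[0,\infty).$$
Use Hölder's inequality, (5.2) with $\psi=1_{(k,\infty)}$, and Step 2 with $s$ large:
$$\int_{E_k}|hDf_h|\le\Big(Ch^\alpha\int_{E_k}\Gamma^q\Big)^{\frac1m}\Big(\int_{E_k}\Gamma^{\frac{m-p}{m-1}}\Big)^{1-\frac1m}\le Ch^{2\beta}|E_k|^{1-\theta}.$$
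For $k\ge M_{2h}$, inequality (5.3) with $\Psi(t)=(t-k)_+$ gives
$$I(k)\le Ch^{2\beta}|E_k|^{1-\theta}.$$
The Sobolev inequality gives
$$I(k)\le C|E_k|^{1/n}\int_{E_k}|Df_h|\le Ch^{2\beta-1}|E_k|^{1+1/n-\theta}.$$
The geometric mean of these bounds, with weights $1-\beta$ and $\beta$, is
$$I(k)\le Ch^\beta|E_k|^{1+\theta}\qquad(k\ge M_{2h}).$$

Since $I'(k)=-|E_k|$ a.e., the function $J=h^{-\beta}I$ satisfies $J\le C$ and $J'\le-ch^{-\beta}J^{1/(1+\theta)}$ on $[M_{2h},\infty)$. It therefore vanishes at $M_{2h}+Ch^\beta$. In other words,
$$M_h\le M_{2h}+Ch^\beta.$$
Summing over $h=2^{-j}h_0$ shows that $\partial_e(\eta u)$ is bounded above. Taking $e=\pm e_1,\dots,\pm e_n$ finishes the proof. ∎

## 6. The endpoint

When $q=p+\alpha$, any positive Hölder exponent makes Proposition 5.1 applicable.

**Proposition 6.1.** *Let $N=1$, $p\ge1$ and $q=p+\alpha$. If $\alpha=1$, assume (H4). Then every locally bounded local minimizer is Hölder continuous near each point.*

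By rescaling $x$ and $u$, which changes only the structural constants, we may assume $B_4\Subset\Omega$ and $|u|\le1$ on $B_4$.

Put $\sigma=1-\alpha$ if $\alpha<1$, and $\sigma=1$ if $\alpha=1$. Then
$$\mathcal B(x;\zeta+b,\zeta)\le|A(x,\zeta+b)-A(x,\zeta)|\,|b|\le C\langle\zeta\rangle^{p-\sigma}\langle b\rangle^q.\tag{6.1}$$
For $\alpha<1$ this follows from the growth of $A$. For $\alpha=1$, apply (H4) along the segment from $\zeta$ to $\zeta+b$. This is the only use of (H4).

### 6.1. A decay estimate

For $K,\Lambda\ge1$ and $x\in B_3$, define
$$r=\frac1{K\Lambda},\qquad\rho_r(h)=r^{-n}e^{-|h|/r}1_{B_1}(h),$$
$$I_r^\pm(x)=\int\rho_r(h)e^{\pm Ku(x+h)}\,dh,\qquad\Pi_r=(I_r^+I_r^-)^{1/2}.$$
The quantity $K^{-1}\log\Pi_r(x)$ measures the oscillation of $u$ near $x$.

Let $\chi$ be Lipschitz and supported in $\overline{B_2}$, with $0\le\chi\le1$ and $|D\chi|\le K$. For fixed $K$ and $\chi$, set
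$$Z(\Lambda)=\int\chi^K\Pi_r\,dx.$$
Finally, put $\kappa=\alpha/(4nm)$ and $N_0=(q+1)/\sigma$.

**Lemma 6.2.** *There is $K_*$, depending only on the structural constants, such that for $K\ge K_*$ and $\Lambda\ge K^{N_0}$,*
$$Z(\Lambda)\le\max\{K,\;e^{-K^\kappa}Z(\Lambda/2)\}.$$

*Proof.* Put $a=K^\kappa$ and $Z=Z(\Lambda)$. Suppose that
$$Z>K\quad\text{and}\quad Z(\Lambda/2)<e^aZ.$$
We derive a contradiction for large $K$. Constants below do not depend on $K$, $\Lambda$ or $\chi$.

**Step 1: a comparison function.** We have $ce^{-K}\le I_r^\pm\le Ce^K$. Differentiating the kernel, including its jump on $\partial B_1$, and using $r\le K^{-2}$, we get for large $K$
$$r|D\log I_r^\pm|\le1+Cr^{1-n}e^{2K-1/r}\le1+1/K.\tag{6.2}$$
Define
$$w=\frac1{2K}\log\frac{I_r^+}{I_r^-},\qquad\zeta=Dw(x),\qquad g=u(x+h)-w(x),\qquad z=Du(x+h).$$
By (6.2), $|\zeta|\le(1+1/K)\Lambda$. Moreover,
$$\int\rho_re^{\pm Kg}\,dh=\Pi_r,\qquad\int\rho_r\sinh(Kg)\,dh=0,\qquad\int\rho_r\cosh(Kg)(z-\zeta)\,dh=0.\tag{6.3}$$
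The first two identities follow from the definition of $w$. The third is the $x$-derivative of the second.

Let $\mathbb E$ denote integration against the probability measure
$$Z^{-1}\chi(x)^K\rho_r(h)\cosh(Kg)\,dh\,dx.$$

**Step 2: tails.** Since $\rho_re^{|h|/(2r)}=2^n\rho_{2r}$, the ratios $R^\pm=2^nI^\pm_{2r}/I_r^\pm$ are at least $1$. By Cauchy–Schwarz,
$$\int\rho_re^{|h|/(4r)}e^{\pm Kg}\,dh\le\Pi_r(R^\pm)^{1/2}\le\Pi_r(R^+R^-)^{1/2}=2^n\Pi_{2r}.$$
Thus $\mathbb Ee^{|h|/(4r)}\le2^ne^a$. With $Y=|h|/(4ar)$, Jensen's inequality gives
$$\mathbb Ee^Y\le2^ne.\tag{6.4}$$

**Step 3: energy.** For fixed $h\in B_1$, the function $u(\cdot+h)$ is a local minimizer for $F(\cdot+h,\cdot)$. Apply Lemma 2.2 with
$$\varphi=-K^{-1}\chi^K\sinh(Kg),\qquad\theta=\chi^K\cosh(Kg),\qquad\xi=\zeta+b,$$
where $b=-\tanh(Kg)D\chi/\chi$. Integrating against $\rho_r(h)\,dh$ gives
$$\mathbb EF(x+h,z)\le\mathbb EF(x+h,\zeta+b).$$
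By (6.3), $\mathbb E[A(x,\zeta)\cdot(z-\zeta-b)]=0$. Hence, by (H3),
$$\mathbb E\mathcal B(x+h;z,\zeta)\le\mathbb E\mathcal B(x+h;\zeta+b,\zeta)+C\Lambda^{q-1}\mathbb E\big[|h|^\alpha(|z-\zeta|+|b|)\big].\tag{6.5}$$

Where $\chi\ge e^{-2}$ we have $|b|\le e^2K$. Where $\chi<e^{-2}$ we have $\chi^{K-q}\Pi_r\le Ce^{-K}$. Since $Z>1$, it follows that $\mathbb E\langle b\rangle^q\le CK^q$.

Put
$$t=\frac{|z-\zeta|}\Lambda,\qquad\epsilon=\Big(\frac aK\Big)^\alpha\ge\frac1K,\qquad X=\Lambda^{-p}\,\mathbb E\mathcal B(x+h;z,\zeta).$$
The number $X$ is finite because $u$ has locally finite energy. As $q-p=\alpha$,
$$|h|^\alpha\Lambda^{q-p}=(4aY/K)^\alpha\le C\epsilon(1+Y).$$
So (6.1) and (6.5) give
$$X\le C\Lambda^{-\sigma}K^q+C\epsilon\,\mathbb E\big[(1+Y)(t+|b|/\Lambda)\big].$$

Here $\Lambda^{-\sigma}K^q\le1/K\le\epsilon$. By Hölder's inequality and (6.4), $\mathbb E[(1+Y)|b|]\le CK\le C\Lambda$. Young's inequality $st\le e^s+t\log(1+t)$, together with (6.4) and Lemma 2.1, gives $\mathbb E[(1+Y)t]\le C(1+X)$. Therefore $X\le C\epsilon(1+X)$, and so $X\le C\epsilon$ for large $K$.

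Now $t\le\epsilon^{1/m}+\epsilon^{1/m-1}\min\{t^m,t\}$, so Lemma 2.1 yields $\mathbb Et\le C\epsilon^{1/m}$. Set $\delta=(|z|/\Lambda-1)_+$. Since $\delta\le t+1/K$,
$$\mathbb E\delta\le C\epsilon^{1/m}.\tag{6.6}$$

**Step 4: a Poincaré inequality.** Let $T=C_1a$, with $C_1\ge1$ to be chosen. For large $K$ we have $(T+2)r\le1$.

Fix $x$. Choose the sign in $f(h)=e^{\pm Kg}$ so that $S=\{h\in B_r:f(h)\le1\}$ has measure at least $|B_r|/2$. We have $|D_hf|=Kf|z|\le f(1+\delta)/r$. Thus, for a.e. $h'\in S$, a.e. unit vector $\omega$, and $0<\tau<(T+1)r$,
$$e^{-\tau/r}f(h'+\tau\omega)\le1+\frac1r\int_0^{(T+1)r}e^{-s/r}(f\delta)(h'+s\omega)\,ds.$$
Multiply by $r^{-n}\tau^{n-1}$ and integrate in $\tau$ and $\omega$. Since $|h'|<r$, we get
$$\int_{B_{Tr}}\rho_rf\,dh\le CT^n\Big(1+r^{n-1}\int\frac{\rho_rf\delta}{|h-h'|^{n-1}}\,dh\Big).$$
The average of $|h-h'|^{1-n}$ over $h'\in S$ is at most $Cr^{1-n}$. Average in $h'$, and add the integral over $\{|h|\ge Tr\}$:
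$$\Pi_r(x)=\int\rho_rf\,dh\le CT^n\Big(1+\int\rho_rf\delta\,dh\Big)+\frac1T\int\rho_rf\,\frac{|h|}r\,dh.$$
Use $f\le2\cosh(Kg)$ and integrate against $\chi^K\,dx/Z$:
$$1\le CT^n(Z^{-1}+\mathbb E\delta)+\frac{8a}T\,\mathbb EY.$$

By (6.4), we can fix $C_1$ so that the last term is at most $1/2$. By (6.6) and $Z>K$, the first term is at most
$$CK^{n\kappa-(1-\kappa)\alpha/m}\le CK^{-\alpha/(4m)}.$$
This is a contradiction for large $K$. ∎

We record how a bound on $Z$ controls the averages $(u)_E$ of $u$. Let $K,\Lambda$ be as in the lemma, suppose $Z(\Lambda)\le K$, and let $\chi=1$ on a ball $U$ of radius at least $1$. By (6.2), $r^n\Pi_r(x)\le CK$ for $x\in U$.

If $E\subset B_\varrho(x)$ has positive measure and $\varrho\le1$, Jensen's inequality gives $r^nI_r^\pm(x)\ge e^{-\varrho/r}|E|e^{\pm K(u)_E}$. So for any two such sets $E,E'$,
$$|(u)_E-(u)_{E'}|\le2\Lambda\varrho+\frac1K\log\frac{CK^2}{|E||E'|}.\tag{6.7}$$

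### 6.2. Proof of Proposition 6.1

Let $\ell$ be a large even integer. Put $U_j=B_{1+2^{-j}}$ and $S_j=2^{(j+1)\ell}$. We prove by induction that
$$|u(x)-u(y)|\le2^{1-j}+S_j|x-y|\quad\text{for all Lebesgue points }x,y\in U_j.\tag{6.8}$$
Choosing $j$ with $2^{-j(\ell+1)}\approx|x-y|$ then gives $u\in C^{0,1/(\ell+1)}(B_1)$. Constants below do not depend on $i$, $j$ or $\ell$.

The case $j=0$ follows from $|u|\le1$. Assume (6.8) for some $j$. Choose $\chi$ equal to $1$ on $U_{j+1}$ and $0$ outside $B_{1+3\cdot2^{-j-2}}$, with $|D\chi|\le2^{j+2}$.

For a Lebesgue point $x\in\operatorname{supp}\chi$, the inequality in (6.8) holds for a.e. $y\in B_1(x)$. Indeed, $y\notin U_j$ implies $S_j|x-y|\ge2$. Inserting this inequality in the definition of $I_r^\pm$ gives, for every $K$,
$$Z(\Lambda)\le C\exp(2^{1-j}K)\quad\text{if }\Lambda\ge2S_j.\tag{6.9}$$

For $i\ge0$, set
$$K_i=(2^{i+j}\ell)^{1+\kappa},\qquad\Lambda_i=2^{2^i\ell}S_j,\qquad\varrho_i=\Lambda_i^{-2}.$$
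If $\ell$ is large enough, then for all $i,j\ge0$,
$$K_i\ge\max\{K_*,2^{j+2}\},\qquad K_i^{N_0}\le2^{2^{i-1}\ell}S_j,\qquad K_i^{1-\kappa}\le2^{i+j-2}\ell.$$
With $K=K_i$, apply Lemma 6.2 a total of $2^{i-1}\ell$ times, starting from $\Lambda_i$, and then use (6.9). For large $\ell$,
$$Z(\Lambda_i)\le\max\big\{K_i,\;C\exp(2^{1-j}K_i-2^{i-1}\ell K_i^\kappa)\big\}=K_i.$$
Thus (6.7) holds with $K=K_i$, $\Lambda=\Lambda_i$ and $U=U_{j+1}$.

Since $K_i\le\Lambda_i$ and $\varrho_{i+1}\ge\Lambda_i^{-4}$, we obtain for $x\in U_{j+1}$
$$|(u)_{B_{\varrho_i}(x)}-(u)_{B_{\varrho_{i+1}}(x)}|\le C\frac{\log\Lambda_i}{K_i}\le C\frac{(2^i+j+1)\ell}{(2^{i+j}\ell)^{1+\kappa}}\le C\ell^{-\kappa}2^{-j-i\kappa}.$$
Summing in $i$ gives $|u(x)-(u)_{B_{\varrho_0}(x)}|\le C\ell^{-\kappa}2^{-j}$ at Lebesgue points.

Let $x,y\in U_{j+1}$ be Lebesgue points with $|x-y|\le1$. Apply (6.7) with $i=0$ at their midpoint, taking $E=B_{\varrho_0}(x)$, $E'=B_{\varrho_0}(y)$ and $\varrho=|x-y|/2+\varrho_0$. Since $\Lambda_0=S_{j+1}$, we conclude that
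$$|u(x)-u(y)|\le S_{j+1}|x-y|+C\ell^{-\kappa}2^{-j}.$$
For $|x-y|>1$ this is trivial. Fixing $\ell$ so large that also $C\ell^{-\kappa}\le1$ completes the induction. ∎

## 7. Proof of Theorem 1

In case 1, apply Proposition 5.1 with $\gamma=0$ if $p\le n$. If $p>n$, apply it with $\gamma=(p-n)/(p-1)$, which Lemma 3.2 permits. In both situations $P_\gamma=q_b$.

In case 2, Proposition 6.1 gives $u\in C^{0,\gamma}$ near each point for some $\gamma>0$. Then $q=p+\alpha<P_\gamma$, and Proposition 5.1 applies again. If $q\le q_s$, Lemma 3.1 removes the boundedness assumption.

Finally assume (S). We use the classical uniformly elliptic result: under (S) with $q=p$, scalar local minimizers have locally Hölder continuous gradient. This is the case $q=p$ of [11, Theorem 1].

Let $|Du|\le M$ on a ball, with $M\ge1$. Choose a cut-off $\chi\in C_c^\infty(B_{3M})$ equal to $1$ on $B_{2M}$. Choose a smooth convex function $W$ that vanishes on $[0,M]$ and satisfies $W''(t)=t^{p-2}$ for $t\ge2M$. For large $T$, the integrand
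$$\tilde F(x,z)=F(x,0)+\chi(z)\big(F(x,z)-F(x,0)\big)+TW(|z|)$$
satisfies (S) with $q=p$ and a larger $L$. Indeed, the cut-off errors are bounded and confined to $2M\le|z|\le3M$, where $W(|z|)$ is positive and uniformly convex.

Since $\partial_z\tilde F(x,Du)=A(x,Du)$, the function $u$ solves the Euler–Lagrange equation of $\tilde F$. By convexity it is a local minimizer for $\tilde F$, and the cited result applies. ∎

## 8. Proof of Theorem 3

### Parts (a) and (c)

Work in $B_1$. Let $0\le\gamma<1$ with $p(1-\gamma)<n$. Put
$$e=\frac x{|x|},\qquad k=(1-\gamma)(p-1),\qquad b=1-\frac k{n-1},$$
$$Z(e)=I+(\gamma-1)e\otimes e,\qquad S(e)=bI+(1-b)e\otimes e.$$
The bounded map $u=|x|^{\gamma-1}x$ lies in $W^{1,p}$, and $Du=|x|^{\gamma-1}Z$. The field $\Sigma=|x|^{-k}S$ lies in $L^{p/(p-1)}$. Away from the origin,
$$\operatorname{div}\Sigma=\big(-kb+(1-b)(n-1-k)\big)|x|^{-k-1}e=0.$$
Since $Se=e$ has mean zero on spheres, $\int_{\partial B_\varrho}(\Sigma e)\cdot\varphi=O(\varrho^{n-k})\to0$ for smooth $\varphi$. So $\operatorname{div}\Sigma=0$ in $B_1$ in the sense of distributions.

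In the vectorial case,
$$S\cdot Z=\gamma+(n-1)b=n-p(1-\gamma)>0.$$
In the scalar case, replace $u$ by its first component and $Z,S,\Sigma$ by their first rows. Writing $e_1=x_1/|x|$, we then have
$$S\cdot Z=\gamma e_1^2+b(1-e_1^2).$$
This is positive if $\gamma>\max\{0,\frac{p-n}{p-1}\}$, a condition that also implies $p(1-\gamma)<n$.

In either case define
$$Q_e(z)=\frac{(S\cdot z)^2}{S\cdot Z}+|z|^2-\frac{(Z\cdot z)^2}{|Z|^2},\qquad G(e,z)=\frac1p(S\cdot Z)^{1-p/2}Q_e(z)^{p/2}.$$
The form $Q_e$ is positive definite and depends smoothly on $e$. Thus $G\approx|z|^p$ and $\partial_{zz}G\approx|z|^{p-2}I$, uniformly in $e$. Also $\partial_zG(e,Z)=S$, so $\partial_zG(e,Du)=\Sigma$ by homogeneity.

We now remove the discontinuity of $G$ at $x=0$. Let $c_0=\min|Z|>0$. Take a smooth $\psi:\mathbb R\to[0,1]$ with $\psi=0$ on $(-\infty,-2]$ and $\psi=1$ on $[-1,\infty)$. Set
$$\vartheta=\psi\Big(\epsilon\log\frac{|z||x|^{1-\gamma}}{c_0}\Big),\qquad F(x,z)=\vartheta\,G(e,z)+(1-\vartheta)|z|^p,$$
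with $\vartheta=0$ when $x=0$ or $z=0$. We have $|\partial_z^j\vartheta|\le C\epsilon|z|^{-j}$ for $j=1,2$. So for a fixed small $\epsilon>0$,
$$F\approx|z|^p,\qquad\partial_{zz}F\approx|z|^{p-2}I.$$

Near $z=Du(x)$ we have $\vartheta=1$, and hence $A(x,Du)=\Sigma$. By convexity, $u$ is a local minimizer.

For fixed $z\ne0$, we have $|D_xA|\le C|z|^{p-1}/|x|$, and $D_xA=0$ where $|x|\le c|z|^{-1/(1-\gamma)}$. Therefore
$$|A(x,z)-A(y,z)|\le C|z|^{p-1}\min\{1,|x-y||z|^{\frac1{1-\gamma}}\}\le C|x-y|^\alpha|z|^{P_\gamma-1}.$$
A constant multiple of $F$ thus satisfies (S), with $\lambda=0$, for every $q\ge P_\gamma$.

It remains to choose $\gamma$. Recall that $|Du|\approx|x|^{\gamma-1}$.

* For (a), take $\gamma$ slightly larger than $\max\{0,\frac{p-n}{p-1}\}$, so that $P_\gamma\le q$. Then $Du$ is unbounded near $0$.
* For (c) with $p<n$, take $\gamma=0$. Since $q\ge p+\alpha\ge n$, we have $Du\notin L^q_{\rm loc}$.
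* For (c) with $p\ge n$, take $\gamma$ slightly larger than $1-n/p$, so that $P_\gamma\le q$ and $q(1-\gamma)\ge n$. Again $Du\notin L^q_{\rm loc}$.

### Part (b)

Let $F(z)=|z|^p+|z_n|^q$ on $\Omega=(-1,1)^n$. This integrand satisfies (H). Write $x=(x',x_n)$ and put $u_0=|x'|^{-(n-1)/q}$.

The condition $q>q_s$ says exactly that $u_0\in W^{1,p}(\Omega)$. Since $\partial_nu_0=0$, its energy is finite. Let $u$ be the minimizer in $u_0+W^{1,p}_0(\Omega)$. Then $\partial_n(u-u_0)\in L^q$, and the one-dimensional Poincaré inequality gives $u-u_0\in L^q(\Omega)$. But $u_0\notin L^q_{\rm loc}(\Omega)$, so $u$ is not locally bounded. ∎

## References

1. A. Kh. Balci, L. Diening, M. Surnachev, *New examples on Lavrentiev gap using fractals*, Calc. Var. PDE 59 (2020).
2. P. Baroni, M. Colombo, G. Mingione, *Regularity for general functionals with double phase*, Calc. Var. PDE 57 (2018).
3. P. Bella, M. Schäffner, *On the regularity of minimizers for scalar integral functionals with (p,q)-growth*, Anal. PDE 13 (2020).
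4. L. Brasco, E. Lindgren, A. Schikorra, *Higher Hölder regularity for the fractional p-Laplacian in the superquadratic case*, Adv. Math. 338 (2018).
5. M. Bulíček, P. Gwiazda, J. Skrzeczkowski, *On a range of exponents for absence of Lavrentiev phenomenon for double phase functionals*, arXiv:2110.13945.
6. M. Colombo, G. Mingione, *Bounded minimisers of double phase variational integrals*, Arch. Ration. Mech. Anal. 218 (2015).
7. G. Cupini, P. Marcellini, E. Mascolo, *Local boundedness of minimizers with limit growth conditions*, J. Optim. Theory Appl. 166 (2015).
8. C. De Filippis, F. De Filippis, P. Hästö, *Intrinsic Schauder estimates at nearly linear growth*, arXiv:2606.01359.
9. C. De Filippis, F. De Filippis, M. Piccinini, *Bounded minimizers of double phase problems at nearly linear growth*, arXiv:2411.14325.
10. C. De Filippis, G. Mingione, *On the regularity of minima of non-autonomous functionals*, J. Geom. Anal. 30 (2020); arXiv:1905.10534 (theorem numbers refer to this version).
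11. C. De Filippis, G. Mingione, *The sharp growth rate in nonuniformly elliptic Schauder theory*, Duke Math. J. 174 (2025); arXiv:2401.07160.
12. E. De Giorgi, *Un esempio di estremali discontinue per un problema variazionale di tipo ellittico*, Boll. Un. Mat. Ital. (4) 1 (1968).
13. M. Eleuteri, P. Marcellini, E. Mascolo, A. Passarelli di Napoli, *On the interplay between (p,q)-growth and x-dependence of the energy integrand: a limit case*, arXiv:2602.12033.
14. M. Eleuteri, A. Passarelli di Napoli, *Lipschitz regularity for a priori bounded minimizers of integral functionals with nonstandard growth*, arXiv:2310.04692.
15. L. Esposito, F. Leonetti, G. Mingione, *Sharp regularity for functionals with (p,q) growth*, J. Differential Equations 204 (2004).
16. P. Hästö, J. Ok, *Regularity theory for non-autonomous problems with a priori assumptions*, Calc. Var. PDE 62 (2023).
17. P. Hästö, J. Ok, *Optimal approximation results for non-standard growth functionals in the super-dimensional case*, arXiv:2611.15428.
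18. J. Hirsch, M. Schäffner, *Growth conditions and regularity, an optimal local boundedness result*, Commun. Contemp. Math. 23 (2021).
19. H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).
20. P. Marcellini, *Regularity and existence of solutions of elliptic equations with p,q-growth conditions*, J. Differential Equations 90 (1991).
21. N. G. Meyers, *An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations*, Ann. Scuola Norm. Sup. Pisa (3) 17 (1963).
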